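\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\widehat{\mathbb{C}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pa}{\partial}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Li}{Li}

\begin{document}
\title{There is only one integrable family of standard maps}
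\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the twist maps $x_{k+1}-2x_k+x_{k-1}=V'(x_k)$, where $V$ is a real
analytic $2\pi$-periodic potential of arbitrary size. We prove that such a map
has a non-constant analytic first integral only if $V$ is one of the potentials
found by Suris. This is the analogue, for these maps, of Birkhoff's conjecture on
integrable billiards. A first integral near a single separatrix is enough. If
$V$ has a unique non-degenerate minimum, it is even enough that infinitely many
of the resonances $2\pi/m$ carry an invariant curve of periodic points.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In this article we determine the analytically integrable maps of standard type.
These are the area-preserving twist maps
\[
(x,y)\mapsto\big(x+y+V'(x),\,y+V'(x)\big)
\]
of the annulus, with $V$ periodic and real analytic. They include Chirikov's
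standard map and describe the equilibria of the Frenkel--Kontorova chain.

Carminati, Marmi and Sauzin \cite{CMS} proved that, for the potentials
$\varepsilon V$ with $\varepsilon$ small, the KAM curves are the values of one
monogenic function of the frequency. They also showed that the resonances forbid
its analytic continuation across the real axis. This obstruction is read off the
Taylor expansion in $\varepsilon$, so it concerns the family as a whole. For an
individual map it can be absent: Suris \cite{Su}, extending a discovery of
McMillan \cite{McM}, found periodic potentials whose maps have a first integral.
The question whether there are others is the counterpart of Birkhoff's conjecture
that ellipses are the only integrable billiards.

Suris classified the one-parameter families which have a first integral
$\Phi_0+\varepsilon\Phi_1$, symmetric in two consecutive positions. Arnaud,
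Massetti and Sorrentino \cite{AMS} studied the destruction of periodic tori along
linear families of potentials. Fierobe and Tsodikovich \cite{FT} proved a local
theorem: a potential close to a small Suris potential is itself of Suris type if
it has periodic invariant curves for all rational rotation numbers in
$[\frac16,\frac13]$. For billiards, after the local theorems of \cite{ADK,KS} and
the centrally symmetric case \cite{BM}, the preprint \cite{OAI} proves that a
table whose caustics fill a neighbourhood of the boundary is an ellipse.

We prove that the Suris potentials are the only ones with an analytic first
integral. We assume no smallness, no symmetry and nothing on the form of the
integral.

The proof follows a separatrix in complex time. This is how Ushiki \cite{Us}
ruled out saddle connections for entire maps. Here $V$ is known only near the
real axis, and it might have singularities of any kind, such as a natural
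boundary. However, a first integral keeps a complex orbit under control far in the
past and far in the future. We show that the finitely many steps in between are
\emph{rational} functions of these data. The derivative of the separatrix is
therefore meromorphic, and a count of zeros and poles identifies the potential.

The idea that the jets at the ends of a finite piece of orbit should determine it
algebraically, and so control analytic continuation, is taken from \cite{OAI}.
There it is proved for billiards by letting the impacts coalesce. That limit has
no counterpart here. We use instead Abel's method from web geometry \cite{PP}, a
deformation argument and reversibility. The final count is in the spirit of
singularity confinement \cite{GRP} and of the degree bounds of \cite{AHH}.

\subsubsection*{Plan of the article}

Section~\ref{secstat} contains the statements. Section~\ref{secalg} gives two
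lemmas of differential algebra. They are used in Section~\ref{secdet} to prove
that a piece of orbit is determined by its ends. In Section~\ref{seccont} we
continue a separatrix meromorphically, and in Section~\ref{seccount} we deduce
that the potential is of Suris type. Section~\ref{secconn} shows that each of our
integrability assumptions provides such a separatrix.

\section{Statement of the results}\label{secstat}

\subsection{Standard maps and Suris potentials}

Throughout, $V$ is a non-constant $2\pi$-periodic real analytic function, $f=V'$
and $F(x)=2x+f(x)$. The orbits of the twist map correspond to the solutions of
\begin{equation}\label{eqmain}
x_{k+1}+x_{k-1}=F(x_k),\qquad k\in\ZZ .
\end{equation}
We work with the map $T\colon(x_0,x_1)\mapsto(x_1,x_2)$ of $\RR^2$, and we regard
each $x_k$ as an analytic function on this plane. Every pair $(x_k,x_{k+1})$ is a
global system of coordinates. With $W_k=F'(x_k)$ we have
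\begin{equation}\label{eqjac}
\dd x_{k+1}+\dd x_{k-1}=W_k\,\dd x_k,\qquad
\dd x_k\wedge\dd x_{k+1}=\dd x_0\wedge\dd x_1 .
\end{equation}

An \emph{invariant graph} is the graph of an increasing homeomorphism $\ph$ of
$\RR$ which commutes with the translation by $2\pi$ and satisfies
$\ph+\ph^{-1}=F$. By Birkhoff's theorem, these are all the essential invariant
curves. We call the graph \emph{$m$-periodic} if $\ph^m=\id+2\pi$.

\begin{definition}
We call $V$ a \emph{Suris potential} if, for some integer $n\ge1$ and some
$a,b\in\CC$ with $|a|,|b|<1$,
\[
V(x)=\mathrm{const}-\frac{2}{n^2}\RE\big(\Li_2(a\ee^{\I nx})+\Li_2(b\ee^{\I nx})\big).
\]
\end{definition}

For such a potential,
\begin{equation}\label{eqBl}
\ee^{\I nF(x)}=B(\ee^{\I nx}),\qquad
B(z)=\frac{(z-\bar a)(z-\bar b)}{(1-az)(1-bz)} .
\end{equation}
Conversely, if $\ee^{\I nF(x)}=B(\ee^{\I nx})$ for some Blaschke product $B$ of
degree two, then $V$ is a Suris potential, because $f$ has zero mean value. The
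function
\begin{equation}\label{eqint}
\RE\Big(\ee^{\I n(x_0-x_1)}+ab\,\ee^{\I n(x_0+x_1)}
-(a+b)\big(\ee^{\I nx_0}+\ee^{\I nx_1}\big)\Big)
\end{equation}
is then a first integral. Indeed it is symmetric in $(x_0,x_1)$, and it is
unchanged when $\ee^{\I nx_1}$ is replaced by $B(\ee^{\I nx_0})\,\ee^{-\I nx_1}$.

\subsection{The classification}

\begin{definition}
A \emph{connection} is an invariant open arc $\Gamma$ whose two ends are fixed
points $O_\pm=(x_\pm,x_\pm)$, and all of whose orbits go from $O_-$ to $O_+$. It
is \emph{integrable} if there is a non-constant real analytic function $I$ on a
connected neighbourhood of $\overline\Gamma$ such that $I\circ T=I$ near
$\overline\Gamma$.
\end{definition}

The fixed points are allowed to be degenerate.

\begin{theorem}\label{thmclass}
The following are equivalent:
\begin{enumerate}
\item[(i)] $V$ is a Suris potential;
\item[(ii)] $T$ has a non-constant real analytic first integral on $\RR^2$;
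\item[(iii)] $T$ has an integrable connection.
\end{enumerate}
\end{theorem}

For an open and dense set of potentials, one need not assume any first integral.

\begin{theorem}\label{thmper}
Suppose that $V$ attains its minimum at a single point of $\RR/2\pi\ZZ$, where
$V''>0$. If $T$ has an $m$-periodic invariant graph for infinitely many $m$, then
$V$ is a Suris potential.
\end{theorem}

This gives a version, for an individual map, of the obstruction found in
\cite{CMS}. We say that a homeomorphism $U$, with $U-\id$ periodic, parametrizes
the invariant graph of $\ph$ with frequency $\omega$ if
$\ph(U(\theta))=U(\theta+\omega)$.

\begin{corollary}\label{corbeta}
Suppose that $V$ has a minimum as in Theorem~\ref{thmper} and is not a Suris
potential. Then, for all large $m$, Mather's $\beta$-function is not
differentiable at $2\pi/m$. Moreover, no sequence of parametrizations of
invariant graphs, with frequencies tending to $2\pi/m$, converges uniformly.
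\end{corollary}

\subsection{A piece of orbit is determined by its ends}

The main tool involves no integrability assumption. For $i\le j$, let
$\cK_{i,j}$ be the field of meromorphic functions on $\RR^2$ generated over $\CC$
by
\begin{itemize}
\item the functions $F^{(r)}(x_k)$, for $r\ge1$ and $k\notin[i,j]$;
\item the functions $x_{i-1},x_i,x_j,x_{j+1}$, and all their partial derivatives
in the coordinates $(x_{i-1},x_i)$.
\end{itemize}
This field records what happens outside the window $[i,j]$, and the composite map
across the window. By \eqref{eqjac}, it is stable under the partial derivatives in
the coordinates $(x_{i-1},x_i)$.

\begin{theorem}\label{thmdet}
For all $k\in\ZZ$ and $N\ge1$, the function $W_k$ belongs to the field
$\cK_{k-N,k+N}(W_{k-N},\dots,W_{k-1})$.
\end{theorem}

\subsection{Comments}

\subsubsection*{The assumptions}

One invariant curve implies nothing, as McMillan observed: any analytic circle
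diffeomorphism $\ph$ defines a standard map through $F=\ph+\ph^{-1}$.
Theorem~\ref{thmper} and the theorem of \cite{FT} use different sets of rotation
numbers, so neither contains the other. Ours is global in the potential. A
potential whose minimal period is $2\pi/n$ is brought to minimal period $2\pi$ by
replacing it with $n^2V(x/n)$.

\subsubsection*{Open questions}

We do not know whether Theorem~\ref{thmper} holds for degenerate or multiple
minima. Nor do we prove that a foliated annulus which stays away from all
separatrices forces $V$ to be a Suris potential.

\section{Two lemmas of differential algebra}\label{secalg}

The first lemma is a form of Abel's method. Let $\cE$ be a field with two
commuting derivations $\pa_1,\pa_2$. Let $\Omega$ be an $\cE$-vector space on
which they act as commuting operators obeying the Leibniz rule. Given
$v=a_1\pa_1+a_2\pa_2$ with $(a_1,a_2)\in\cE^2\setminus\{0\}$, we call an element
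of $\Omega$ \emph{$v$-finite} if it lies in a finite-dimensional subspace stable
under $v$.

\begin{lemma}\label{lemAbel}
Suppose that $\omega$ is $v_0$-finite and that $\omega=\omega_1+\dots+\omega_q$,
where $\omega_i$ is $v_i$-finite and $v_i$ is not proportional to $v_0$. Then the
derivatives of $\omega$ of all orders span a finite-dimensional space over $\cE$.
\end{lemma}

\begin{proof}
Filter the ring $\cD=\cE[\pa_1,\pa_2]$ by the order. Its graded ring is
$\cE[p_1,p_2]$. A finitely generated $\cD$-module has a characteristic variety,
which can only decrease on passing to a submodule or a quotient. The module is
finite-dimensional when this variety is contained in $\{0\}$. For these facts, see
\cite[Appendix~D]{HTT}.

A $v$-finite element is killed by a monic polynomial in $v$. So the module it
generates has its variety in the line $a_1p_1+a_2p_2=0$. The variety of
$\cD\omega$ thus lies in the line of $v_0$. It also lies in the union of the other
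lines, since $\cD\omega\subset\sum\cD\omega_i$.
\end{proof}

From now on, a \emph{differential field} is a field of quotients of
complex-valued real analytic functions on a connected open set $U\subset\RR^2$. It
contains $\CC$ and is stable under the partial derivatives $\pa_1,\pa_2$ of a
given system of coordinates.

If $\cE\subset\cE'$ are differential fields, we denote by
$\delta\colon\cE'\to\Omega_{\cE'/\cE}$ the universal $\cE$-derivation. The
dimension of $\Omega_{\cE'/\cE}$ is the transcendence degree of $\cE'$ over $\cE$.
The partial derivatives act on this space, with $\pa_i\delta b=\delta\pa_ib$.

\begin{lemma}\label{lemdef}
Suppose that $\cE'$ is generated over $\cE$ by finitely many functions and their
derivatives, and has finite transcendence degree over $\cE$. Let $a\in\cE'$ be
transcendental over $\cE$. Then, at a generic point $p\in U$, there is a field
homomorphism $b\mapsto b^s$, from $\cE'$ to the germs of meromorphic functions of
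the point and of a parameter $s$ at $(p,0)$, with the following properties. It
commutes with $\pa_1,\pa_2$, it is the identity on $\cE$, and
\[
b^0=b,\qquad a^s(p)=a(p)+s .
\]
Any finitely many given germs $b^s$ may be assumed analytic at $(p,0)$.
\end{lemma}

\begin{proof}
For $r$ large, the derivatives of order $\le r$ of the generators contain a
transcendence basis. Those of order $r+1$ are then algebraic over them.
Differentiating their minimal polynomials shows that the derivatives of order
$\le r+1$ generate $\cE'$ as a field.

So $\cE'=\cE(w_1,\dots,w_q,w)$, where $w_1=a,w_2,\dots,w_q$ is a transcendence
basis and $w$ has a minimal polynomial $Q$. We have
$\pa_jw_i=R_{ij}(w_1,\dots,w_q,w)$, with $R_{ij}$ rational over $\cE$. At a
generic point, all the coefficients involved are analytic, and the denominators
and $\pa Q/\pa w$ do not vanish.

Solving $Q=0$ for $w$, we obtain a Pfaffian system for $(w_1,\dots,w_q)$. Its
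compatibility conditions hold in $\cE'$, hence identically, because the $w_i$ are
algebraically independent. By the Frobenius theorem, there is a solution $(w_i^s)$
whose value at $p$ is that of $(w_1+s,w_2,\dots,w_q)$. We define $b^s$ by
substituting it in a rational expression for $b$.
\end{proof}

\section{Proof of Theorem~\ref{thmdet}}\label{secdet}

Let $v_k=(\pa_2x_k)\pa_1-(\pa_1x_k)\pa_2$, a vector field tangent to the level
curves of $x_k$. These fields are pairwise non-proportional. Indeed, $f$ is
bounded, so on a level curve of $x_j$ we have $x_k=(k-j)x_{j+1}+O(1)$ for $k>j$.

Let $\delta$ be a derivation commuting with $\pa_1,\pa_2$. For a function $G$ of
one variable, set
\[
[G]_k=\delta\big(G(x_k)\big)-G'(x_k)\,\delta x_k .
\]
A direct computation gives
\begin{equation}\label{eqbr}
\pa_i[G]_k=(\pa_ix_k)\,[G']_k,\qquad\text{hence}\quad v_k[G]_k=0 .
\end{equation}
By \eqref{eqmain},
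\begin{equation}\label{eqvar}
\delta x_{k+1}+\delta x_{k-1}-W_k\,\delta x_k=[F]_k .
\end{equation}

\subsection{Algebraic dependence}

\begin{proposition}\label{propalg}
The functions $W_i,\dots,W_j$ are algebraic over $\cK_{i,j}$.
\end{proposition}

\begin{proof}
We may take $\cK=\cK_{1,M}$, with coordinates $(x_0,x_1)$. Suppose that some
$W_k$, $1\le k\le M$, is transcendental over $\cK$. We reach a contradiction in
five steps.

\medskip\noindent\emph{Step 1. The window has finite transcendence degree.}
Let $\cE'$ be the differential field generated over $\cK$ by $x_1,\dots,x_M$. It
is generated, as a field, by the $x_k$ and the $F^{(r)}(x_k)$, $1\le k\le M$.

In $\Omega_{\cE'/\cK}$ we have $\delta x_k=0$ for $k=0,1,M,M+1$. Multiply
\eqref{eqvar} by $\pa x_k/\pa x_1$ and sum by parts, using \eqref{eqjac}. This
gives
\[
\sum_{k=1}^M\frac{\pa x_k}{\pa x_1}\,[F]_k=0 .
\]
The coefficients are non-zero and the $k$th term is $v_k$-finite. By
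Lemma~\ref{lemAbel} and \eqref{eqbr}, the $[F^{(r)}]_k$ span a finite-dimensional
space. By \eqref{eqvar} it contains the $\delta x_k$, so it is all of
$\Omega_{\cE'/\cK}$.

\medskip\noindent\emph{Step 2. An abelian relation.}
Apply Lemma~\ref{lemdef} to $\cK\subset\cE'$ and to the transcendental $W_k$. Let
$D=\pa/\pa s$ at $s=0$. Put $y_k=Dx_k$ for $1\le k\le M$ and $y_k=0$ otherwise. By
\eqref{eqbr} and \eqref{eqvar} with $\delta=D$, on a small open set,
\begin{equation}\label{eqy}
y_{k+1}+y_{k-1}-W_ky_k=h_k(x_k)
\end{equation}
for some analytic functions $h_k$ of one variable, and
\begin{equation}\label{eqDF}
D\big(F^{(r)}(x_k)\big)=h_k^{(r)}(x_k)+F^{(r+1)}(x_k)\,y_k,\qquad 1\le k\le M .
\end{equation}

If all the $y_k$ were constant, \eqref{eqjac} would give $DW_k=0$ for all $k$,
which is false. Let $N-1$ be the last index for which $y_k$ is not constant.
Replace $y_k$ by $0$ for $k\ge N$. This changes each $h_k$ by a linear combination
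of $1$ and $F'$. Now $y_k=0$ unless $2\le k\le N-1$, and $h_N(x_N)=y_{N-1}$ is not
constant.

Let $g_k$ be a primitive of $h_k$ and $u_j=\sum_{j<k\le N}g_k(x_k)$. By
\eqref{eqy} and downward induction,
\begin{equation}\label{eqdu}
\dd u_j=y_j\,\dd x_{j+1}-y_{j+1}\,\dd x_j .
\end{equation}
In particular $u_0=\sum_{k=1}^Ng_k(x_k)$ is constant.

\medskip\noindent\emph{Step 3. Differential equations for $F$ and $h_k$.}
Let $\cE''$ be the differential field generated over $\CC$ by $x_0,\dots,x_{N+1}$
and the $g_k(x_k)$. We now take for $\delta$ the universal derivation to
$\Omega_{\cE''/\CC}$. By \eqref{eqy}, \eqref{eqvar} and summation by parts,
$\sum h_k(x_k)\,\delta x_k=\sum y_k[F]_k$. So $\delta u_0=0$ reads
\[
\sum_{k=1}^N\big([g_k]_k+y_k[F]_k\big)=0 .
\]
The $k$th term is $v_k$-finite. By Lemma~\ref{lemAbel}, the derivatives of the
term of index $N-1$ span a finite-dimensional space. Applying $v_{N-1}$ to this
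term gives $h_N'(x_N)\,(v_{N-1}x_N)\,[F]_{N-1}$, and the coefficient is not zero.
Hence the $[F^{(r)}]_{N-1}$ span a finite-dimensional space.

It follows that the derivatives of $F$ generate a field of finite transcendence
degree over $\CC$. So $F'$ satisfies a polynomial equation
$Q(F',\dots,F^{(R)})=0$ with constant coefficients. We choose it of minimal order
and degree, so that $\pa Q/\pa F^{(R)}$ does not vanish identically on $F$.

Apply $D$ to this equation at $x_k$ and use \eqref{eqDF}. The terms containing
$y_k$ cancel, and we get
\begin{equation}\label{eqlin}
\sum_{r=1}^R\frac{\pa Q}{\pa F^{(r)}}(F',\dots,F^{(R)})\;h_k^{(r)}=0 .
\end{equation}
The functions $1$ and $F'$ solve this linear equation too, so it still holds for
the modified $h_k$.

\medskip\noindent\emph{Step 4. For $0\le j\le N$, $u_j$ is an exponential
polynomial in $(x_j,x_{j+1})$.}
Let $\cP_j$ be the field generated over $\CC$ by the $F^{(r)}(x_k)$ with $r\ge1$
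and $k<j$. We first note that \emph{$W_j$ is transcendental over $\cP_j$.}
Otherwise, composing with the powers of $T$, each $\cP_{k+1}$ would be algebraic
over $\cP_k$. Then every $W_k$ would be algebraic over $\cP_1\subset\cK$, contrary
to our assumption.

We argue by downward induction, starting from $u_N=0$. Suppose the claim true for
$u_{j+1}$. Then
\[
u_j=g_{j+1}(x_{j+1})+u_{j+1}\big(x_{j+1},F(x_{j+1})-x_j\big)
\]
is killed by $p(\pa/\pa x_j)$ for some non-zero polynomial $p$, the derivative
being taken at fixed $x_{j+1}$. Let $(a_i)$ be a basis of the kernel of
$p(\dd/\dd x)$. By \eqref{eqdu},
\[
u_j=\sum_ia_i(x_j)\Psi_i(x_{j+1}),\qquad y_j=\sum_ia_i(x_j)\Psi_i'(x_{j+1}) .
\]
We must show that the $\Psi_i'$ are exponential polynomials. This is clear if
$j\le1$, since $y_j=0$. Let $j\ge2$ and use the coordinates
$(\sigma,\tau)=(x_{j-1},x_j)$. In them,
\begin{equation}\label{eqp}
p(\pa_\tau+W_j\pa_\sigma)\,y_j=0 .
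\end{equation}
By \eqref{eqy}, $y_j=\sum_{1\le k<j}J_k\,h_k(x_k)$ with $J_k\in\cP_j$.

The field $\cP_j$ is differential for these coordinates, and it contains the
components of $\dd x_k$ for $k\le j$. Consider the differential field generated
over it by $W_j$ and the $h_k(x_k)$, $1\le k<j$. By Step~3 it has finite
transcendence degree over $\cP_j$. Apply Lemma~\ref{lemdef} with $a=W_j$.

The function $W_j^s$ depends on $\tau$ only, and differs from $W_j$ for $s\ne0$.
Each $h_k(x_k)^s$ is again a function of $x_k$, and it solves the same linear
equation \eqref{eqlin}, whose coefficients lie in $\cP_j$. So the functions
$y_j^s=\sum J_k\,h_k(x_k)^s$ stay in a finite-dimensional vector space over $\CC$.
Letting $s\to0$, we see that $y_j$ is a linear combination of finitely many
$y_j^s$ with $s\ne0$.

By \eqref{eqp}, $y_j^s$ is killed by $p(\pa_\tau+W_j^s\pa_\sigma)$. We may
therefore apply Lemma~\ref{lemAbel} over the field of meromorphic germs in $\tau$
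alone. It shows that $y_j$ satisfies a non-trivial linear differential equation in
$\sigma$ whose coefficients depend only on $\tau$. Thus, for generic $\tau$,
\[
\sigma\mapsto\sum_ia_i(\tau)\,\Psi_i'\big(F(\tau)-\sigma\big)
\]
is an exponential polynomial. Choose finitely many generic values $\tau_l$ for
which the matrix $\big(a_i(\tau_l)\big)$ is invertible. We conclude that each
$\Psi_i'$ is an exponential polynomial.

\medskip\noindent\emph{Step 5. The contradiction.}
We have $u_{j-1}(\sigma,\tau)=g_j(\tau)+u_j\big(\tau,F(\tau)-\sigma\big)$. Suppose
that $j\ge1$ and that an exponent $\gamma\ne0$ occurs in the second variable of
$u_j$. Let $A(x_j)\,x_{j+1}^{\,r}\,\ee^{\gamma x_{j+1}}$ be the corresponding term
with $r$ maximal. The coefficient of $\sigma^r\ee^{-\gamma\sigma}$ in $u_{j-1}$ is
$\pm A(\tau)\,\ee^{\gamma F(\tau)}$. Hence
\begin{equation}\label{eqquot}
\ee^{\gamma F}\text{ is a quotient of exponential polynomials.}
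\end{equation}
Now $u_{N-1}=g_N(x_N)$, where $g_N$ is an exponential polynomial which is not
affine, and $N\ge3$. There are two cases.

Suppose that $g_N$ has an exponent $\kappa\ne0$. For $j=N-1$ the factor $A$ is
constant. So $\ee^{\kappa F}$ is an exponential polynomial, and its exponents occur
in the second variable of $u_{N-2}$. Being periodic, $\ee^{\kappa f}$ is a Laurent
polynomial in $\ee^{\I x}$, and it is not a monomial. Thus $f'$ is meromorphic in
$\CC$ and has poles, with residues of the form $\nu/\kappa$, where $\nu$ is a
positive integer. Since $f'$ is real, conjugate poles have conjugate residues, so
$\kappa$ is real. But $u_{N-2}$ contains an exponent $\gamma=2\kappa+\I l$ with
$l\in\ZZ\setminus\{0\}$. By \eqref{eqquot}, the residues $\gamma\nu/\kappa$ of
$\gamma f'$ are integers. This is absurd, as $\gamma$ is not real.

Suppose that $g_N$ is a polynomial, of degree $e\ge2$. The coefficient of
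$\sigma^{e-1}$ in $u_{N-2}$ is a non-constant affine function of $F(\tau)$. So $f$
is a non-constant trigonometric polynomial, and $u_{N-2}$ contains an exponent
$\gamma=\I l\ne0$. The entire function $\ee^{\I lF}$ has infinite order, which
contradicts \eqref{eqquot}.
\end{proof}

\subsection{Reversibility removes the ambiguity}

\begin{proof}[Proposition~\ref{propalg} implies Theorem~\ref{thmdet}]
We may take $k=0$. Set $\cK=\cK_{-N,N}$ and
\[
\cF_-=\cK(W_{-N},\dots,W_{-1}),\quad \cF_+=\cK(W_1,\dots,W_N),\quad
\cL=\cK(W_{-N},\dots,W_N).
\]
These are finite extensions of $\cK$. So they are stable under the partial
derivatives $\pa_1,\pa_2$ in the coordinates $(x_{-N-1},x_{-N})$.

Run \eqref{eqjac} from either end of the window. The components of $\dd x_{-1}$ lie
in $\cF_-$, those of $\dd x_1$ lie in $\cF_+$, and those of $\dd x_0$ lie in both.
Since $W_0\,\dd x_0=\dd x_1+\dd x_{-1}$,
\begin{equation}\label{eqsum}
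W_0\in\cF_++\cF_- .
\end{equation}

Let $w_\pm$ be the trace of $W_0$ from $\cL$ to $\cF_\pm$, divided by the degree.
The derivation $v_0$ preserves $\cF_\pm$, so it commutes with these traces, and it
kills $W_0$. Hence $w_\pm$ are functions of $x_0$ alone.

The involution $(x_0,x_1)\mapsto(x_0,x_{-1})$ of the plane exchanges $x_j$ and
$x_{-j}$ for all $j$. It preserves $\cK$, because the derivatives of an inverse map
are rational in those of the map. It exchanges $\cF_+$ and $\cF_-$ and fixes $W_0$,
so it exchanges $w_+$ and $w_-$. But it fixes every function of $x_0$. Therefore
$w_+=w_-$. Call this element $w$; it lies in $\cF_+\cap\cF_-$.

Let $G$ be the Galois group of a normal closure of $\cL$ over $\cK$. This closure
is a $\QQ$-vector space, on which we choose a $G$-invariant positive definite inner
product. Averaging over the subgroup which fixes $\cF_\pm$ is the orthogonal
projection onto $\cF_\pm$, and it sends $W_0$ to $w$. So $W_0-w$ is orthogonal to
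$\cF_+$ and to $\cF_-$. By \eqref{eqsum} it lies in their sum. Thus
$W_0=w\in\cF_-$.
\end{proof}

\section{Meromorphic continuation of a connection}\label{seccont}

In this section and the next, $\Gamma$ is an integrable connection. We prove the
implication (iii)$\Rightarrow$(i) of Theorem~\ref{thmclass}.

We use Moser's normal form \cite{Mo}. Near a hyperbolic fixed point with positive
eigenvalues, there are analytic area-preserving coordinates $(\xi,\eta)$ in which
\begin{equation}\label{eqMoser}
T(\xi,\eta)=\big(\ee^{\Lambda}\xi,\ee^{-\Lambda}\eta\big),
\end{equation}
where $\Lambda>0$ is an analytic function of $\xi\eta$. Expanding in powers of
$\xi$ and $\eta$ shows that every analytic first integral is then a function of
$\xi\eta$.

\subsection{Parametrization near the ends}

Let $I_0$ be the value of $I$ on $\overline\Gamma$. The singular points of the
reduced complex curve $\{I=I_0\}$ are isolated and are permuted by $T$, so none
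lies on $\Gamma$. Hence $I-I_0=\pm c^\ell$ near $\Gamma$, where $c$ is an analytic
submersion. We have $c\circ T=c$, since $T$ preserves the orientations of the plane
and of $\Gamma$.

The Hamiltonian vector field of $c$ commutes with $T$. So $T$ is the map at time
$\tau(c)$ of its flow, where $\tau$ is analytic and $\tau(0)\ne0$. Let $\Xi$ be
this vector field multiplied by $\tau(c)$. Following its flow from a transversal
gives a local diffeomorphism $\Phi(t,c)$, defined near $\RR\times\{0\}$, with
$T\Phi(t,c)=\Phi(t+1,c)$. We put
\[
X=x_0\circ\Phi,\qquad X_k(t,c)=X(t+k,c)=x_k\circ\Phi .
\]
Then
\begin{equation}\label{eqarea}
\dd X_0\wedge\dd X_1=A(c)\,\dd t\wedge\dd c,\qquad A(0)\ne0 .
\end{equation}

\begin{lemma}\label{lemends}
For $L$ large, $X$ extends holomorphically near $U_-\times\{0\}$, with values close
to $x_-$, where
\[
U_-=\begin{cases}
\{\RE t\le-L\}&\text{if $O_-$ is hyperbolic,}\\
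\{|t|\ge L,\ |\arg(-t)|\le3\pi/4\}&\text{otherwise.}
\end{cases}
\]
In the first case, $X$ has a period $2\pi\I/\Lambda(c)$ in $t$, and $X(t,0)\to x_-$
as $\RE t\to-\infty$. In the second, $X(t,0)\to x_-$ as $|t|\to\infty$. The
symmetric statement holds at $O_+$, on a set $U_+$.
\end{lemma}

\begin{proof}
The end of $\Gamma$ lies on an irreducible branch of the complex curve
$\{I=I_0\}$, of multiplicity $e$. Choose a real Puiseux parameter $u$ on this
branch, positive on $\Gamma$. The map $T$ induces an analytic map $\psi$ with
$\psi(u)>u$ for small $u>0$, and $\psi'(0)^e>0$ is an eigenvalue of $\dd T(O_-)$.

If $O_-$ is hyperbolic, $c$ is a function of $\xi\eta$. The flow of $\Xi$ is then
$(\ee^{\Lambda t}\xi,\ee^{-\Lambda t}\eta)$, and the claim follows.

Otherwise $\psi(u)=u+bu^\nu+\cdots$, with $b>0$ and $\nu\ge2$. Write
$I-I_0=G^\ell H$, where $G$ is a reduced equation of the branch. Then
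$c=G\cdot(\pm H)^{1/\ell}$ and $\Xi$ continue analytically along the punctured
branch. On it, $\Xi=u^\gamma a(u)\,\pa_u$, with $\gamma$ rational, $a$ analytic and
$a(0)\ne0$. The time from $u$ to $\psi(u)$ is $1$, so $\gamma=\nu$ and $a(0)=b$.

Thus $t\sim-u^{1-\nu}/((\nu-1)b)$ as $u\to0$ in any sector. So $u(t)$ extends to
$U_-$, does not vanish, and tends to $0$ at infinity. As $U_-$ is simply connected,
the flow of $\Xi$ extends $\Phi$ to a neighbourhood of $U_-\times\{0\}$.
\end{proof}

\subsection{Continuation between the ends}

\begin{proposition}\label{propmero}
The form $\dd X$ and the functions $F^{(r)}(X)$, $r\ge1$, extend meromorphically
to a neighbourhood of $\CC\times\{0\}$.
\end{proposition}

\begin{proof}
Fix a closed rectangle $K\subset\CC$ centred at $0$. Call a function on $\RR^2$
\emph{good} if the germ at $(0,0)$ of its pull-back by $\Phi$ extends
meromorphically to a neighbourhood of $K\times\{0\}$. Define good forms in the same
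way. The good functions form a field.

By Lemma~\ref{lemends}, there is $k_0$ such that $x_k$ and all the $F^{(r)}(x_k)$
are good for $|k|\ge k_0$. For such $k$ and $k+1$, the partial derivatives in the
coordinates $(x_k,x_{k+1})$ preserve goodness. Consequently, if $|k|<k_0$ and
$N=2k_0$, all the elements of $\cK_{k-N,k+N}$ are good.

By Theorem~\ref{thmdet} and induction on $k$ from left to right, every $W_k$ is
good. By \eqref{eqjac}, so is every $\dd x_k$. Finally,
$F^{(r+1)}(x_0)=\dd\big(F^{(r)}(x_0)\big)/\dd x_0$ is good by induction on $r$.
\end{proof}

Exchanging $x_0$ and $x_1$ conjugates $T$ to $T^{-1}$. So we may assume that we are
in one of the two following cases.
\begin{itemize}
\item $O_-$ is hyperbolic. The extensions then have period $2\pi\I/\Lambda(c)$. We
put $Y=\CC^*$, with coordinate $\ee^{\Lambda(c)t}$.
\item Neither $O_-$ nor $O_+$ is hyperbolic. Then $U_-\cup U_+$ is a punctured
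neighbourhood of infinity. We put $Y=\CC$, with coordinate $t$.
\end{itemize}
In both cases our functions are meromorphic near $Y\times\{0\}$. The shift
$S\colon t\mapsto t+1$ acts on $Y$, and all its orbits are infinite.

\begin{corollary}\label{corrat}
There are a periodic meromorphic function $z(x)$ near the real axis and a rational
form $\alpha$ on $\PP$ with the following properties.
\begin{enumerate}
\item[(a)] $\dd x=z^*\alpha$, and $F'$ is a rational function of $z$.
\item[(b)] $Z=z(X)$ is meromorphic near $Y\times\{0\}$, and it is rational and
non-constant on $c=0$.
\item[(c)] The set $\Sigma$ of the poles of $\alpha$ has at least two elements.
\end{enumerate}
\end{corollary}

\begin{proof}
On $c=0$, the functions $F'(X)$ and $F''(X)$ are meromorphic on $Y$. They are
bounded at its ends by Lemma~\ref{lemends}, so they are rational. Hence the field
$\CC(F',F'')$ embeds in a field of rational functions of one variable. By
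L\"uroth's theorem it equals $\CC(z)$, for some rational function $z$ of $F'$ and
$F''$. Take $\alpha=\dd(F')/F''$. This gives (a) and (b).

If $\alpha$ had no non-zero residue, $x$ would be a rational function of the
periodic function $z$. So $\alpha$ has a non-zero residue, and (c) follows from the
residue theorem.
\end{proof}

\section{Counting zeros and poles}\label{seccount}

Let $P=\pa_tX$, and write $Z_k=Z\circ S^k$ and $P_k=P\circ S^k$. Call \emph{special}
the zeros and poles of $\alpha$ and the poles of $F'$, viewed as a function of $z$.
The values $z(x_\pm)$ are not special, because $z^*\alpha=\dd x$.

\subsection{Generic fibres}

Choose small discs around $z(x_\pm)$ which contain no special value. Choose a
compact annulus or disc $\cD_0\subset Y$ such that, for $c=0$ and outside the
interior of $\cD_0$, the following hold: $X$ is locally holomorphic, $P\ne0$, and
$Z$ lies in those discs. Let $\cD$ be a larger compact annulus or disc whose
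interior contains $\cD_0$ and $S^{\pm1}\cD_0$.

For small $c$, the same properties hold on
$(\cD\cup S^{\pm1}\cD)\setminus\cD_0$. By the argument principle, $Z(\cdot,c)$ takes
every value outside the small discs the same number $d\ge1$ of times in $\cD$. The
zeros and poles of $P_1$ in $\cD$ correspond under $S$ to those of $P_0$, and so do
the points where $Z_1$ and $Z_0$ are special.

Consider the curves, other than $c=0$, along which $P_0$ or $P_1$ has a zero or a
pole, or $Z_0$ or $Z_1$ takes a special value. Fix a small generic $c\ne0$. Over it,
these curves are smooth, disjoint and transverse to the fibre. Near a point of one
of them, write its equation as $u=t-t_0(c)=0$. In a local coordinate of $\PP$,
\[
Z_i=z_i(c)+u^{e_i}\cdot(\text{unit}),\qquad e_i\ge1,\quad i=0,1 .
\]
There are two possibilities. Either $z_i$ is constant, and we say that $Z_i$ is
\emph{fixed} at this point. Or $z_i'(c)\ne0$ and $z_i(c)$ is not special, and we say
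that $Z_i$ is \emph{moving}.

Let $\rho_\Sigma$, $\rho'$ and $\mu$ be the sums of $e_0-1$ over the points of $\cD$
where, respectively, $Z_0\in\Sigma$, $Z_0$ is fixed outside $\Sigma$, and $Z_0$ is
moving. The corresponding sums for $Z_1$ are the same. At every point,
\begin{equation}\label{eqord}
\ord P_i=(e_i-1)+e_i\ord_{z_i}\alpha .
\end{equation}
As $\alpha$ has degree $-2$, summing over $\cD$ gives
\begin{equation}\label{eqsumord}
\sum\ord P_i=\rho_\Sigma+\rho'+\mu-2d .
\end{equation}

\subsection{The form $\alpha$ has two simple poles}

By \eqref{eqarea},
\begin{equation}\label{eqg}
g:=\frac{A(c)}{P_0P_1}=s_1-s_0,\qquad\text{where}\quad
s_i=\frac{\pa_cZ_i}{\pa_uZ_i}
\end{equation}
in the coordinates $(u,c)$. If $Z_i$ is fixed, $s_i$ vanishes at $u=0$. If $Z_i$ is
moving, $s_i$ has order exactly $1-e_i$. In particular, $g$ has at most $2\mu$ poles
in $\cD$, counted with multiplicity.

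We now count its zeros. If $Z_0$ and $Z_1$ are both in $\Sigma$ at some point, then
$\ord g\ge2$ there, by \eqref{eqord}. Suppose that only one of them is, say $Z_0$.
If $Z_1$ were moving, we would have $\ord g=1-e_1=-\ord P_1$, hence $\ord P_0=0$,
which is false. So $Z_1$ is fixed and $\ord g\ge1$. Therefore $g$ has at least
$2(d\,|\Sigma|-\rho_\Sigma)$ zeros in $\cD$.

By \eqref{eqsumord}, the number of zeros of $g$ minus its number of poles is
$4d-2(\rho_\Sigma+\rho'+\mu)$. Combining the two bounds, we obtain
\[
d\,|\Sigma|+\rho'\le2d .
\]
Since $|\Sigma|\ge2$, we conclude that $|\Sigma|=2$, that $\rho'=0$, and that both
bounds are attained. In particular,
\begin{equation}\label{eqeq}
\text{if exactly $j\ge1$ of $Z_0,Z_1$ lie in $\Sigma$, then $\ord g=j$.}
\end{equation}

Suppose that $\alpha$ has a multiple pole. Then $\ord P_0\le-2$ at some point
$p\in\cD_0$. By \eqref{eqeq}, $Z_1(p)\notin\Sigma$ and
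$\ord P_1=-\ord P_0-1\ge1$. As we saw, $Z_1$ is fixed at $p$.

Now look at $g$ at the point $Sp$. If $Z_2(p)$ were not in $\Sigma$, the left-hand
expression in \eqref{eqg} would give $\ord g\le-e_2$, where $e_2$ is the
ramification index of $Z_2$ at $p$. The right-hand one gives $\ord g\ge1-e_2$. So
$Z_2(p)\in\Sigma$, and \eqref{eqeq} yields $\ord P_2=-\ord P_1-1=\ord P_0$.

Thus $S^2p$ is again a multiple pole of $P$, and it lies in $\cD_0$. Repeating the
argument gives infinitely many poles in $\cD_0$, which is absurd. Hence both poles of
$\alpha$ are simple.

\subsection{End of the proof of (iii)$\Rightarrow$(i)}

After a M\"obius transformation, $\Sigma=\{0,\infty\}$ and
$\alpha=\dd z/(\I nz)$, and we may take $z=\ee^{\I nx}$. Since $z$ is periodic, $n$
is an integer. We may assume $n\ge1$, replacing $z$ by $1/z$ if necessary.

Consider the rational form $\varpi=F'\,\dd z/z=\dd\log\ee^{\I nF}$. Equation
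\eqref{eqmain} gives
\[
Z^*\varpi=\frac{\dd Z_1}{Z_1}+\frac{\dd Z_{-1}}{Z_{-1}} .
\]
So $Z^*\varpi$ has only simple poles, with integer residues. Every pole of $\varpi$
is a special value, hence is attained by $Z$, so it is simple. Since $\rho'=0$, the
map $Z$ is unramified over the poles which lie in $\CC^*$. The residues of $\varpi$
at these poles are therefore integers.

The mean value of $F'$ is $2$, so the residues inside the unit circle add up to $2$.
It follows that the residue at $0$ is an integer too, and then so is the one at
$\infty$. Thus
\[
\ee^{\I nF(x)}=B(\ee^{\I nx})
\]
for a rational function $B$, which has modulus $1$ and winding number $2$ on the unit
circle.

On $c=0$ we have the identity $B(Z_0)=Z_1Z_{-1}$, where $Z_{-1},Z_0,Z_1$ are
non-constant rational functions of the same degree. Hence $\deg B\le2$. As $B$ has
two more zeros than poles in the unit disc, it is a Blaschke product of degree two.
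So $V$ is a Suris potential. \qed

\section{Construction of integrable connections}\label{secconn}

\subsection{End of the proof of Theorem~\ref{thmclass}}

The implication (i)$\Rightarrow$(ii) is given by \eqref{eqint}. It remains to prove
(ii)$\Rightarrow$(iii). Let $I$ be a non-constant analytic first integral, and let
$x_-<x_+$ be two consecutive global minima of $V$. Aubry--Mather theory \cite{Ba}
provides an orbit going from $O_-=(x_-,x_-)$ to $O_+=(x_+,x_+)$. It lies in the real
analytic curve $C=\{I=I(O_-)\}$.

Remove from $C$ the fixed points of $T$ and the singular points of its reduced
complexification. They form a discrete invariant set. Our orbit avoids this set,
because it accumulates at $O_-$. Finitely many half-branches of $C$ end at $O_-$, and
$T$ permutes them.

In fact $T$ preserves each of them. The matrix $\dd T(O_-)$ has trace
$2+V''(x_-)\ge2$, so its eigenvalues are positive. It therefore fixes every half-line
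which is fixed by one of its powers, in particular the tangent half-line of each
half-branch. The half-branches with a given tangent half-line are ordered from left to
right, and $T$ preserves this order.

Let $\Gamma$ be the component of what remains of $C$ that contains a point of our orbit
close to $O_-$. It is an invariant arc, and it contains the whole orbit. Its ends are
thus $O_-$ and $O_+$, and $T$ acts monotonically on it. So $\Gamma$ is an integrable
connection. \qed

\subsection{Proof of Theorem~\ref{thmper}}

We place the minimum at $0$. Let $\ph_m$ define the $m$-periodic graphs. The maps
$\ph_m$ and $\ph_m^{-1}$ are increasing with sum $F$, so they are uniformly Lipschitz.
Along a subsequence, $\ph_m$ converges uniformly to a homeomorphism $\ph\ge\id$ with
$\ph+\ph^{-1}=F$. It has a fixed point, since $\min(\ph_m-\id)\le2\pi/m$.

Let $u$ be a primitive of $\id-\ph^{-1}$ and set
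\[
G(x,x')=\tfrac12(x'-x)^2+V(x)+u(x)-u(x').
\]
Then $\pa_xG=\ph(x)-x'$ and $\pa_{x'}G=\ph^{-1}(x')-x$. So $G$ is constant on the
graph of $\ph$ and strictly larger elsewhere. Since $G(x,x)=V(x)$, the fixed points of
$\ph$ are exactly the global minima of $V$, that is, the points of $2\pi\ZZ$.

The graph $\Gamma$ of $\ph$ over $(0,2\pi)$ is therefore a connection from $O_-=(0,0)$
to $O_+=(2\pi,2\pi)$. These fixed points are hyperbolic, so $\Gamma$ is an analytic arc.
Let $c_-=\xi\eta$ be the first integral given by \eqref{eqMoser} near $O_-$. Let $c_+$
be its translate by $(2\pi,2\pi)$, defined near $O_+$.

Choose $\varepsilon>0$ such that the graph of $\ph$ over $[-\varepsilon,\varepsilon]$
lies in the chart of \eqref{eqMoser}. The same then holds for $\ph_m$ when $m$ is large.
Take a point $p\in\Gamma$ with abscissa in $(0,\varepsilon)$, and an integer $N$ such
that $T^Np$ has abscissa in $(2\pi-\varepsilon,2\pi)$.

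Let $p'$ be a point of the graph of $\ph_m$ close to $p$, with $m$ large. The points
$T^Np',\dots,T^mp'$ have increasing abscissas, and $T^mp'=p'+(2\pi,2\pi)$. So they all
lie in the domain of $c_+$, and
\[
c_+(T^Np')=c_+(T^mp')=c_-(p').
\]
The analytic function $c_+\circ T^N-c_-$ thus vanishes near $p$ on a sequence of graphs
which converge to $\Gamma$ and are disjoint from it. Hence it vanishes identically.

Transported along $\Gamma$ by $T$, the functions $c_-$ and $c_+$ therefore define one
analytic first integral near $\overline\Gamma$. The connection is integrable, and
Theorem~\ref{thmclass} applies. \qed

\begin{proof}[Theorem~\ref{thmper} implies Corollary~\ref{corbeta}]
For $m$ large there is no $m$-periodic invariant graph. The first assertion follows from
Mather's theorem \cite{Ma}: $\beta$ is differentiable at a rational rotation number only
if an invariant curve consists of periodic orbits with that rotation number.

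For the second, suppose that $U_j\to U$ uniformly, where $U_j$ parametrizes the graph of
$\ph_j$ with frequency $\omega_j\to2\pi/m$. The $\ph_j$ and their inverses are uniformly
Lipschitz, so a subsequence converges to a map $\ph$ defining an invariant graph. We have
$\ph(U(\theta))=U(\theta+2\pi/m)$, and $U$ is onto. So $\ph^m=\id+2\pi$, a contradiction.
\end{proof}

\end{document}
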